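\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.1cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defin}[theorem]{Definition}
\renewcommand{\proofname}{Proof ---}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\QQ}{\mathfrak{Q}}
\newcommand{\Aloc}{\mathfrak{A}_{\mathrm{loc}}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bp}{\boldsymbol{p}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\sH}{\mathsf{H}}
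\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center}
{\LARGE\bf On thermal and finite density correlation functions\\[2mm] in the Sinh-Gordon 1+1 dimensional quantum field theory}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{8mm}
\centerline{\bf Abstract}
\vspace{3mm}
\noindent
This work constructs the correlation functions of the Sinh-Gordon quantum field theory, as defined by its $S$-matrix, at finite density and at every positive temperature. For any coupling, the thermodynamic limit exists for all bounded local operators and depends only on the local occupation function. The limit satisfies the KMS condition when the occupation function is given by the thermodynamic Bethe Ansatz. Slowly modulated states remain in local equilibrium at all macroscopic times and follow the equations of generalised hydrodynamics.

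\tableofcontents

\section{Introduction}

The bootstrap program takes the $S$-matrix of an integrable quantum field theory in 1+1 dimensions as its only input, and aims at computing the correlation functions from it. The Sinh-Gordon model \cite{GV} is the simplest interacting example. Its local operators are described by their form factors, which solve a system of functional equations \cite{KW,Smirnov}. Two lines of work have given a mathematical meaning to this description. The first one deals with the form factor series. Kozlowski \cite{Koz} proved their convergence for space-like two-point functions. Kozlowski and Simon then obtained all the terms of the multipoint series \cite{KS1}, and showed that convergence implies the Wightman axioms \cite{KS2}. The second one, initiated by Schroer \cite{Schroer} and carried out by Lechner \cite{Le03,BL,Le08,AL}, expresses locality through commutation relations with the Zamolodchikov--Faddeev operators and produces algebras of bounded local operators. Bostelmann and Cadamuro \cite{BC} related these commutation relations to the form factor equations.

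All these results concern the vacuum sector. Many applications of integrable field theories take place at positive temperature or at a finite density of particles. There, the physics literature relies on three predictions. Homogeneous stationary states, the generalised Gibbs ensembles, should be labelled by an occupation function $n(\theta)$ of the rapidity \cite{LM,PS}. The thermal state should correspond to $n=1/(1+\ee^{\eps})$, where $\eps$ solves the thermodynamic Bethe Ansatz (TBA) equation \cite{YY,Zam}. Finally, a slowly modulated state should look like one of these ensembles around each point of space-time, with an occupation function transported by the equation of generalised hydrodynamics \cite{CDY,BCDF}.

The usual derivations place the theory in a box and impose Bethe equations on the rapidities. The bootstrap provides neither a box nor a position space wave function, so these arguments do not apply to the theory that it defines. Thermal states can be obtained abstractly from a nuclearity hypothesis \cite{BJ}, or from a path integral when one is available \cite{HK}, but neither method relates them to the $S$-matrix. We are not aware of an earlier construction of the thermal states, or of the generalised Gibbs ensembles, of the bootstrap theory. Generalised hydrodynamics has been proven for classical systems such as hard rods \cite{BDS}, the box-ball system \cite{CS} and the Toda lattice \cite{AN}. On the quantum side, it was derived in \cite{BE} for the rational Calogero model, where the velocities are not dressed, and steps towards a derivation for the Lieb--Liniger gas were proposed in \cite{DH}.

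The purpose of this work is to establish the three predictions for the Sinh-Gordon model. We start from explicit density matrices $\omega_{k,L}$ which describe a cloud of about $L$ particles with phase space profile $k^2$, and prove the following.
\begin{itemize}
\item For each occupation function $n$, there is a translation invariant, locally normal state $\omega_n$ on the algebra of local operators. It is the thermodynamic limit of every cloud whose local occupation function is $n$ (Theorem \ref{thm:limit}).
\item For every local operator $A$ and every point $\bx$ of space-time, $\omega_{k,L}(A(L\bx))$ converges to $\omega_{n(\bx,\cdot)}(A)$, where $n$ solves $\partial_{x_0}n+v^{\rm eff}\partial_{x_1}n=0$ (Theorem \ref{thm:ghd}).
\item If $n$ is given by the TBA equation at inverse temperature $\beta$, then $\omega_n$ satisfies the KMS condition at inverse temperature $\beta$ (Theorem \ref{thm:kms}).
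\end{itemize}
Since $A$ may be a product of local operators at arbitrary points, these statements cover multipoint functions in all kinematic regimes. There is no restriction on the coupling or on the temperature, no smallness condition on the density, and no convergence hypothesis.

The proofs use nothing about $A$ except its locality. Locality implies an exchange relation between $A$ and the operator that annihilates a distant particle. This relation allows one to move the particles of the cloud, from the outside inwards, into auxiliary Fock spaces. It also determines the effect of a confining wall on $A$, which turns out to be the convolution term of the TBA equation. Several ingredients are borrowed. The passage to fermionic variables appears in \cite{Le08,AL}. The fixed point equation \eqref{eq:Y} is the contraction map of \cite{BDS}, in the form given to it in generalised hydrodynamics by \cite{DSY,HD}. The reading of the Bethe phase as a shift of free coordinates follows \cite{DH}.

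The paper is organised as follows. Section \ref{sec:model} recalls the operators of the model and introduces the states $\omega_{k,L}$. Section \ref{sec:exch} gathers some estimates and proves the exchange relation. Section \ref{sec:density} is devoted to finite density: Subsection \ref{sub:removal} removes the distant particles, Subsection \ref{sub:limit} takes the thermodynamic limit and Subsection \ref{sub:ghd} deduces the hydrodynamic equation. Section \ref{sec:thermal} proves the KMS property. Appendix \ref{app} contains the proofs of three lemmas on free fermions and one-particle operators.

\section{The local operators \& the finite density states of the Sinh-Gordon model}
\label{sec:model}

\subsection{The Zamolodchikov--Faddeev operators}

Fix a mass $m>0$ and a coupling $0<\mathfrak b<1/2$. The $S$-matrix is
\begin{equation}
S(\theta)=\frac{\sinh\theta-\ii\sin 2\pi\mathfrak b}{\sinh\theta+\ii\sin 2\pi\mathfrak b}=-\ee^{\ii\delta(\theta)},\qquad
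\delta(\theta)=2\arctan\frac{\sinh\theta}{\sin 2\pi\mathfrak b}.
\end{equation}
The phase $\delta$ is odd, and it is bounded and holomorphic in a strip around $\R$. Its derivative $\varphi=\delta'$ is even and positive, and has integral $2\pi$. We set
\[
(\varphi\star f)(\theta)=\int\varphi(\theta-a)f(a)\,\frac{\dd a}{2\pi},\qquad\text{so that}\qquad \varphi\star 1=1 .
\]

Let $\hh$ be the fermionic Fock space over $L^2(\R,\dd\theta)$, with creation and annihilation operators $c^\dagger(\theta)$, $c(\theta)$. Its vectors are functions of a finite \emph{configuration} of rapidities. We write $\Gamma$ and $\dd\Gamma$ for the second quantisations. A real function $h(\theta)$ defines a charge and an automorphism,
\[
Q_h=\dd\Gamma(h),\qquad \alpha_h(A)=\ee^{\ii Q_h}A\,\ee^{-\ii Q_h}.
\]
The particle number is $N=Q_1$ and the Hamiltonian is $H=Q_{m\cosh}$. The translate of $A$ by $\bx=(x_0,x_1)$ is
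\[
A(\bx)=\alpha_{\bp\cdot\bx}(A),\qquad \bp(\theta)\cdot\bx=m(x_0\cosh\theta-x_1\sinh\theta).
\]
The sign $\sigma=-$ will refer to the left and $\sigma=+$ to the right. For $a\in\R$, put
\begin{equation}\label{eq:z}
h^-_a(\theta)=-\tfrac12\delta(\theta-a),\qquad h^+_a(\theta)=\tfrac12\delta(\theta-a)+\pi,\qquad
z_\sigma^\dagger(a)=c^\dagger(a)\,\ee^{\ii Q_{h_a^\sigma}},
\end{equation}
and let $z_\sigma(a)$ be the adjoint of $z^\dagger_\sigma(a)$. A direct computation gives
\[
z_-^\dagger(a)z_-^\dagger(b)=S(a-b)\,z_-^\dagger(b)z_-^\dagger(a),\qquad
z_-(a)z_-^\dagger(b)=S(b-a)\,z_-^\dagger(b)z_-(a)+\delta_{a;b},
\]
where $\delta_{a;b}$ is the Dirac mass. Moreover, $z_+^\dagger$ commutes with $z_-^\dagger$ and agrees with it on the vacuum. Thus $z_-^\dagger$ and $z_+^\dagger$ are the Zamolodchikov--Faddeev operators which insert a particle on the left and on the right. The incoming states $z_-^\dagger(\theta_1)\cdots z_-^\dagger(\theta_j)\Omega$, with $\theta_1>\dots>\theta_j$, identify $\hh$ with the Hilbert space of \cite{KS1,Le08}. All smeared operators are taken linear in the test function $f$, and are bounded by $\|f\|(N+1)^{1/2}$.

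We shall constantly use the one-particle boost generator $\xi=\ii\partial_\theta$, whose eigenfunctions are $\ee^{-\ii\xi\theta}$. For a wave packet, $\xi$ is the position multiplied by the energy.

\subsection{Local and quasi-local operators}

For a test function $f$ on $\R^{1,1}$, let $f^\pm(\theta)=\int\ee^{\pm\ii\bp(\theta)\cdot\bx}f(\bx)\dd^2\bx$. Let $\mathfrak M_\sigma$ be the von Neumann algebra generated by the self-adjoint operators $z^\dagger_\sigma(f^+)+z_\sigma(f^-)$, with $f$ real and supported in the wedge $\{\sigma x_1>|x_0|\}$. The algebras $\mathfrak M_+$ and $\mathfrak M_-$ are each other's commutants \cite{Le03,BL}. The algebra of the double cone $\{|x_0|+|x_1|<r\}$ and the algebra of all local operators are
\[
\mathfrak A(r)=\big\{A\;:\;A\big((0,-\sigma r)\big)\in\mathfrak M_\sigma'\ \text{ for }\sigma=\pm\big\},\qquad \Aloc=\bigcup_{r>0}\mathfrak A(r).
\]
The vacuum is cyclic for $\mathfrak A(r)$ when $r$ is large enough \cite{Le08,AL}. This fact shows that local operators are abundant; it is not used in the proofs.

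The automorphisms $\alpha_h$ do not preserve $\Aloc$, so we need a larger class. Put $\langle\xi\rangle_\sigma=1+\max(\sigma\xi,0)$. For a bounded operator $A$, let $[A]_{\sigma,f}$ be the larger of the norms of the two forms
\[
(1+H)^{-1/2}\,[z_\sigma^\dagger(f),A]\,(1+H)^{-1/2}\qquad\text{and}\qquad(1+H)^{-1/2}\,[z_\sigma^\dagger(f),A^*]\,(1+H)^{-1/2}.
\]

\begin{defin}
A bounded operator $A$ is quasi-local if there are constants $q$ and $C_j$ such that
\begin{equation}\label{eq:ql}
[A]_{\sigma,f}\le C_j\,\ee^{q(j+1)t}\,\big\|\langle\xi\rangle_\sigma^{-j}f\big\|
\end{equation}
for $\sigma=\pm$, all $j\ge0$, all $t\ge1$ and all $f$ supported in $[-t,t]$. These operators form a space $\QQ$. A subset of $\QQ$ is called bounded if $\|A\|$ is bounded on it and $q$, $C_j$ can be chosen uniformly.
\end{defin}

\begin{lemma}\label{lem:ql}
\begin{enumerate}
\item[i)] Let $G$ be real and smooth, with derivatives of orders $1,\dots,j+1$ bounded by $D\ge1$ on $[-t-1,t+1]$. Replacing $A$ by $\alpha_G(A)$ multiplies the constant in \eqref{eq:ql} by at most $C_j'\,t^{1/2}D^{j+1}$.
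\item[ii)] The unit ball of $\mathfrak A(r)$ is a bounded subset of $\QQ$.
\item[iii)] If $A_1$, $A_2$ range over a bounded subset of $\QQ$ on which $\|[H,A_i]\|$ is bounded, then $A_1A_2$ ranges over a bounded subset of $\QQ$.
\end{enumerate}
\end{lemma}

\begin{proof}
i) One has $[\alpha_G(A)]_{\sigma,f}=[A]_{\sigma,uf}$, where $u$ is $\ee^{-\ii G}$ times a cut-off equal to $1$ on $[-t,t]$. Since $\langle\xi\rangle_\sigma^{-j}\le(1+|\xi-\xi'|)^j\langle\xi'\rangle_\sigma^{-j}$, multiplication by $u$ increases the weighted norm by a factor at most $C\int(1+|\nu|)^j|\hat u(\nu)|\dd\nu\le C\|u\|_{H^{j+1}}$.

ii) By i), it is enough to bound $[A]_{\sigma,f}$ for $A\in\mathfrak M_\sigma'$. If a test function $F$ is supported in the wedge, then $F^-(\theta)=F^+(\theta-\ii\sigma\pi)$, that is, $F^-=\ee^{-\pi\sigma\xi}F^+$. The functions $F^+$ form a dense subspace which is invariant under translations in $\theta$, hence a core for $\ee^{-\pi\sigma\xi}$. So $A$ commutes, as a form on the domain of $N^{1/2}$, with $z^\dagger_\sigma(f)+z_\sigma(\ee^{-\pi\sigma\xi}f)$ for every $f$ in the domain of $\ee^{-\pi\sigma\xi}$. We apply this to $\one_{\sigma\xi\ge0}f$, and estimate the contribution of $\one_{\sigma\xi<0}f$ directly. As $mN\le H$, we get $[A]_{\sigma,f}\le C\|A\|\,\|\min(1,\ee^{-\pi\sigma\xi})f\|$.

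iii) The operators $A_i$ and $A_i^*$ are bounded on the domain of $H^{1/2}$, so the Leibniz rule applies.
\end{proof}

Let $\cE$ be the real Hilbert space of the functions $h=u\cosh^2$ such that
\[
\|h\|_\cE^2=\int|\hat u(\nu)|^2\,\ee^{\sqrt{|\nu|}}\,\dd\nu<\infty .
\]
Its elements satisfy $|h^{(j)}(\theta)|\le C_j\|h\|_\cE\cosh^2\theta$, so $\alpha_h$ preserves $\QQ$. The space $\cE$ contains the constants, the functions $\bp\cdot\bx$, and every function that is real on $\R$ and bounded and holomorphic in a strip around it. The maps $a\mapsto h_a^\sigma$ are bounded from $\R$ to $\cE$, together with all their derivatives.

\subsection{The slowly modulated states}

Let $K$ be a Hilbert--Schmidt operator with values in the one-particle space and $\|K\|<1$, and let $\gamma=KK^*$. We denote by $\omega_K$ the quasi-free state with density matrix $\det(1-\gamma)\,\Gamma\big(\gamma(1-\gamma)^{-1}\big)$. It commutes with $N$. A function $a(\xi,\theta)$ is quantised as the operator with kernel
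\[
\Op(a)(\theta,\theta')=\int\ee^{-\ii\xi(\theta-\theta')}a(\xi,\theta')\,\frac{\dd\xi}{2\pi}.
\]
Then $f(\xi)\Op(a)=\Op(fa)$ and $2\pi\|\Op(a)\|_\HS^2=\|a\|_{L^2}^2$.

\begin{defin}
A profile is a smooth function $k(y,\theta)\ge0$ such that $\sup k<1$ and, for some $b>0$, every derivative of $k$ is $\mathrm O\big(\exp[-(|y|+\cosh\theta)^b]\big)$. The set of profiles is denoted by $\cS$. A subset of $\cS$ is bounded if these conditions hold uniformly. An occupation function is a function of the form $n(\theta)=k^2(0,\theta)$ with $k\in\cS$.
\end{defin}

For $k\in\cS$ and large $L$, we set
\begin{equation}
K_{k,L}=\Op\big(k(\xi/L,\theta)\big),\qquad \omega_{k,L}=\omega_{K_{k,L}}.
\end{equation}
This is a normal state of the vacuum representation, with of the order of $L$ particles spread over a length of order $L$. It is quasi-free only with respect to $c$ and $c^\dagger$. The interaction lies in the relation between these operators and the local ones.

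\section{Toward the thermodynamic limit: the exchange relation}
\label{sec:exch}

From now on $L$ is a large parameter and $\Lambda=\sqrt{\ln L}$, so that $\ee^{q\Lambda}=L^{o(1)}$ for every $q$. We write $u\lesssim v$ when $|u|\le L^{o(1)}v$, and we call a quantity \emph{negligible} if it is $\mathrm O(L^{-j})$ for every $j$. All estimates are uniform on bounded subsets of $\QQ$, $\cS$ and $\cE$. We fix a cut-off $\zeta(\theta)$ equal to $1$ on $[-\Lambda,\Lambda]$ and supported in $[-\Lambda-1,\Lambda+1]$, with derivatives bounded uniformly in $L$.

A configuration is \emph{tame} if it has at most $L^{11/10}$ particles, all with $|\theta|\le\Lambda-1$. A property of the configuration holds \emph{typically} in a vector $\Psi$ if the projection of $\Psi$ on the configurations which violate it is negligible. In all the vectors that we use, each moment of $N$ grows at most polynomially in $L$. Such a projection therefore remains negligible after multiplication by a power of $N$. Mixed states are represented by vectors of $\hh\otimes\mathfrak k$, where $\mathfrak k$ is an auxiliary space on which no operator acts.

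\subsection{An average over the commuting flows}

Let $\sZ$ be the centred Gaussian random function whose Cameron--Martin space is $\cE$. It equals $\cosh^2$ times a smooth stationary process with spectral density proportional to $\ee^{-\sqrt{|\nu|}}$. For $R>0$, we define
\begin{equation}
A_R=\E\,\alpha_{R\sZ}(A).
\end{equation}
We say that an $L$-dependent operator $A$ of bounded norm is \emph{admissible} if, for every $j\ge 0$,
\begin{equation}\label{eq:adm}
[A]_{\sigma,f}\le C_j\,L^{(j+1)/2}\big\|\langle\xi\rangle_\sigma^{-j}f\big\|\qquad\text{whenever }\operatorname{supp}f\subset[-\Lambda-2,\Lambda+2].
\end{equation}
The elements of a bounded subset of $\QQ$ are admissible.

\begin{lemma}\label{lem:avg}
Let $A\in\QQ$ and $h\in\cE$. Then
\begin{equation}\label{eq:avg}
\big\|\mathrm{ad}_{Q_h}^j(A_R)\big\|\le\sqrt{j!}\,\Big(\frac{\|h\|_\cE}{R}\Big)^j\|A\|,\qquad\text{and so}\qquad
\|\alpha_h(A_R)-A_R\|\le\frac{\|h\|_\cE}{R}\,\|A\| .
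\end{equation}
The operators $A_R$ with $R\le1$ form a bounded subset of $\QQ$, and converge strongly to $A$ as $R\to0$. For fixed $R$, the commutators $[Q_h,A_R]$ with $\|h\|_\cE\le1$ form a bounded subset of $\QQ$. For $R=L^{9/20}$, the operator $A_R$ is admissible.
\end{lemma}

\begin{proof}
Let $W$ be the Gaussian variable of variance $\|h\|_\cE^2$ associated with $h$. The Cameron--Martin formula reads
\[
\alpha_{th}(A_R)=\E\Big[\exp\Big(\frac{tW}{R}-\frac{t^2\|h\|^2_\cE}{2R^2}\Big)\alpha_{R\sZ}(A)\Big].
\]
Differentiating at $t=0$ produces Hermite polynomials in $W$, whose $L^2$ norms give \eqref{eq:avg}. The supremum of $|\sZ^{(j)}|$ on $[-t,t]$ is $\mathrm O(\ee^{3t})$ in every $L^p$. The statements on $\QQ$ and on admissibility thus follow from Lemma \ref{lem:ql} i). Finally, $\ee^{\ii RQ_\sZ}\to1$ strongly for each sample of $\sZ$.
\end{proof}

\subsection{Some auxiliary estimates}

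The next two lemmas are proven in Appendix \ref{app}. The first one also holds for fermions with several components.

\begin{lemma}\label{lem:qf}
Let $K$, $K'$ be Hilbert--Schmidt operators of norm at most $c_0<1$, and let $\Psi$ represent $\omega_K$.
\begin{enumerate}
\item[i)] $\|\omega_K-\omega_{K'}\|\le C(c_0)\,\|K-K'\|_\HS$.
\item[ii)] $\|(\dd\Gamma(b)-\Tr K^*bK)\Psi\|\le\|bK\|_\HS$ for any bounded one-particle operator $b$.
\item[iii)] If $\|K\|_\HS^2\lesssim L$ and $h$ is a bounded real function, then $\|(Q_h-\omega_K(Q_h))^j\Psi\|\lesssim L^{j/2}$ for every $j$.
\end{enumerate}
\end{lemma}

By iii) and Markov's inequality, $|Q_h-\omega_K(Q_h)|\le L^{11/20}$ holds typically. By using a grid of mesh $L^{-2}$, one sees that such a bound holds simultaneously for all $h=\varphi(\theta-\cdot)$ with $|\theta|\le\Lambda+1$.

\begin{lemma}\label{lem:op}
Let $k\in\cS$, $L^{3/5}\le\ell\le\lambda\le L$ and $K=K_{k,\lambda}$. Let $f(\xi)$ satisfy $|f^{(j)}|\le C_j\ell^{-j}$ for $j\ge0$, and $\|f'\|_{L^2}\le C\ell^{-1/2}$.
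\begin{enumerate}
\item[i)] $\|K\|\le\sup k+o(1)$.
\item[ii)] Let $g\in\cE$ and $k_g(y,\theta)=k(y-g'(\theta),\theta)$. Then
\[
\|\ee^{-\ii\lambda g}K\ee^{\ii\lambda g}-K_{k_g,\lambda}\|_\HS\lesssim\lambda^{-1/2},\qquad
\E\,\|\ee^{-\ii R\sZ}K\ee^{\ii R\sZ}-K\|_\HS\lesssim R\lambda^{-1/2}.
\]
\item[iii)] If $f$ is real and $\psi$ is a bounded Lipschitz function with values in a Hilbert space, then
\[
\Tr\big(K^*f(\xi)\psi(\theta)f(\xi)K\big)=\iint f^2(\xi)\,k^2(\xi/\lambda,a)\,\psi(a)\,\frac{\dd\xi\,\dd a}{2\pi}+\mathrm O\big(\sqrt{\lambda/\ell}\,\big).
\]
\item[iv)] The operator $\one_{|\theta|>\Lambda/2}f(\xi)K$ has a negligible Hilbert--Schmidt norm. So does $f(\xi)K\one_J(\xi)$ if the set $J$ is at distance at least $\ell$ from $\operatorname{supp}f$.
\item[v)] If $\kappa$ is bounded and $|\kappa^{(j)}|\le C_jL^{-j/2}$ for $j\ge1$, then $\one_{|\theta|\ge t+1}\,\kappa(\xi)\,\one_{|\theta|\le t}$ has a negligible norm for $t\le\Lambda$.
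\end{enumerate}
\end{lemma}

In particular, configurations are typically tame in the states $\omega_{f(\xi)K}$.

\subsection{The exchange relation}

For $\Psi\in\hh$, we denote by $c\Psi$ the element $\theta\mapsto c(\theta)\Psi$ of $L^2(\R;\hh)$. Functions of $\theta$ or of $\xi$ act on the first variable of this space. For $\Phi\in L^2(\R;\hh)$, the bracket $\langle\Phi,c\Psi\rangle$ means $\langle\int c^\dagger(\theta)\Phi(\theta)\dd\theta,\Psi\rangle$. Once $\sigma$ is fixed, we associate with each operator $B$ on $\hh$ the multiplication operator on $L^2(\R;\hh)$ given by
\begin{equation}\label{eq:bold}
\mathbf B(\theta)=\alpha_{h_\theta^\sigma}(B).
\end{equation}
The next proposition says that $c(\theta)B\approx\mathbf B(\theta)c(\theta)$ for particles lying far on the side $\sigma$. It replaces, at finite density, the reduction formula on which the vacuum expansions of \cite{KS1} are based.

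\begin{prop}\label{prop:exch}
Let $A$ be admissible and $B=\alpha_G(A)$, where $G$ is real and $|G^{(j)}|\le C_jL^{11/10}$ on $\operatorname{supp}\zeta$ for $j\ge1$. Let $\Psi$ be supported on tame configurations. Let $\Phi\in L^2(\R;\hh)$ have its $\xi$-spectrum in $\{\sigma\xi\ge r\}$, and be supported on tame configurations $\{\theta_i\}$ for which
\begin{equation}\label{eq:margin}
r+\sigma G'(\theta)-\frac12\sum_i\varphi(\theta-\theta_i)\;\ge\;L^{29/50}\qquad\text{for all }|\theta|\le\Lambda+1 .
\end{equation}
Then $\big|\langle\zeta\Phi,cB\Psi\rangle-\langle\zeta\Phi,\mathbf B\,c\Psi\rangle\big|\le\mathrm O(L^{-\infty})\|\Phi\|\,\|\Psi\|$.
\end{prop}

\begin{proof}
Set $\Psi_1=\ee^{-\ii Q_G}\Psi$ and $\Phi_1(\theta)=\zeta(\theta)\ee^{-\ii G(\theta)}\ee^{-\ii Q_{h^\sigma_\theta}}\ee^{-\ii Q_G}\Phi(\theta)$. By \eqref{eq:z}, the difference to be estimated equals
\begin{equation}\label{eq:defect}
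\int\Big\{\langle z_\sigma^\dagger(\theta)\Phi_1(\theta),A\Psi_1\rangle-\langle\Phi_1(\theta),A\,z_\sigma(\theta)\Psi_1\rangle\Big\}\,\dd\theta .
\end{equation}
On the configuration $\{\theta_i\}$, the function $\Phi_1$ is obtained from $\Phi$, up to a constant phase, by multiplication by $\zeta\ee^{-\ii T}$. Here $T(\theta)=G(\theta)+\sum_ih^\sigma_\theta(\theta_i)$, and thus
\[
\sigma T'(\theta)=\sigma G'(\theta)-\frac12\sum_i\varphi(\theta-\theta_i),\qquad |T^{(j)}|\le C_jL^{11/10}\quad(j\ge1).
\]
Write $d=L^{29/50}$, and consider $\int\zeta\,\ee^{\ii(u-\xi)\theta-\ii T(\theta)}\dd\theta$ for $\sigma\xi\ge r$ and $\sigma u\le d/2$. By \eqref{eq:margin}, the derivative of the phase has modulus at least $D=(\sigma\xi-r)+(d-\sigma u)\ge d/2$. Each integration by parts gains a factor $C(D^{-1}+L^{11/10}D^{-2})\le CD^{-1/10}$. The integral is therefore $\mathrm O(D^{-j})$ for every $j$. Writing $\Phi_1(\theta)=\int\ee^{-\ii u\theta}\hat\Phi_1(u)\dd u$, we obtain
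\begin{equation}\label{eq:nonstat}
\int_{\sigma u\le d/2}\|\hat\Phi_1(u)\|\,\dd u\le\mathrm O(L^{-\infty})\|\Phi\| .
\end{equation}

Let $\tilde\zeta$ be a cut-off equal to $1$ on $\operatorname{supp}\zeta$ and supported in $[-\Lambda-2,\Lambda+2]$, and let $f_u=\tilde\zeta\ee^{-\ii u\theta}$. Then $\Phi_1=\int f_u\hat\Phi_1(u)\dd u$, and $\|\langle\xi\rangle_\sigma^{-j}f_u\|\lesssim\langle u\rangle_\sigma^{-j}$. The energy of a tame configuration is $\lesssim L^{11/10}$. Hence \eqref{eq:defect} is bounded by
\[
L^2\,\|\Psi\|\int[A]_{\sigma,f_u}\|\hat\Phi_1(u)\|\,\dd u .
\]
For $\sigma u\le d/2$, we use \eqref{eq:nonstat} and \eqref{eq:adm} with $j=0$. For $\sigma u>d/2$, we use the Cauchy--Schwarz inequality and \eqref{eq:adm} with $j$ large. This contribution is negligible because $d=L^{29/50}$ exceeds $L^{1/2}$ by a power of $L$.
\end{proof}

We shall use this proposition with the following extensions. By the Cauchy--Schwarz inequality, it remains true after tensoring with an auxiliary space, and in a direct integral where $G$ depends on the fibre. Next, both brackets are always bounded by $\|A\|\,\|(N+1)^{1/2}\Phi\|\,\|(N+1)^{1/2}\Psi\|$. For vectors of polynomially bounded norm, the conditions on the configurations thus only need to hold typically. Finally, we shall take $\Phi=\kappa(\xi)c\Psi'$ with $\Psi'$ typically tame and $\kappa$ as in Lemma \ref{lem:op} v). Then $(1-\zeta)\Phi$ is negligible, and $\zeta$ may be inserted or omitted. The configurations in $\Phi$ come from those in $\Psi'$ by deleting one particle, which changes the left-hand side of \eqref{eq:margin} by $\mathrm O(1)$.

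\section{The finite density correlation functions}
\label{sec:density}

\subsection{The removal of the distant particles}
\label{sub:removal}

Given $k\in\cS$ and $g\in\cE$, consider the equation
\begin{equation}\label{eq:Y}
Y(\theta)=-g'(\theta)+\frac12\iint\varphi(\theta-a)\,\sgn\big(Y(a)-y\big)\,k^2(y,a)\,\frac{\dd y\,\dd a}{2\pi}.
\end{equation}
Since $\varphi\star1=1$, the right-hand side is a contraction for the supremum norm of $Y+g'$, with constant $\sup k^2<1$. There is thus a unique solution with $Y+g'$ bounded, and all the derivatives of $Y+g'$ are then bounded. We set
\begin{equation}
\tilde k(y,\theta)=k\big(y+Y(\theta),\theta\big),\qquad n^{k,g}(\theta)=\tilde k^2(0,\theta).
\end{equation}
The profile $\tilde k$ stays in a bounded subset of $\cS$ when $k$ and $g$ stay in bounded sets. The function $n^{k,g}$ is the \emph{local occupation function} seen by the operator $\alpha_{Lg}(A)$ in the state $\omega_{k,L}$.

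Choose $0<\eta\le1$ with $(1+\eta)\sup k^2<1$. Let $\vartheta$ be a smooth non-decreasing function equal to $0$ on $(-\infty,1]$ and to $\pi/2$ on $[1+\eta,\infty)$, and let $\chi(y)=\cos\vartheta(|y|)$. For an occupation function $n$, we denote by $\varpi_{n,\ell}$ the quasi-free state associated with $\chi(\xi/\ell)\sqrt{n(\theta)}$. It describes a homogeneous cloud of size $\ell$.

\begin{prop}\label{prop:removal}
Let $A\in\QQ$, $R=L^{9/20}$, $L^{3/5}\le\ell\le L^{5/8}$ and $\ell\le\lambda\le L$. Let $n=n^{k,g}$ and
\[
\Delta=\big\|\chi(\xi/\ell)\big(\tilde k(\xi/\lambda,\theta)-\sqrt{n(\theta)}\,\big)\big\|_{L^2(\dd\xi\dd\theta)} .
\]
There is an $\cE$-valued random variable $X$ with $\E\|X\|_\cE^2\lesssim\lambda$ such that
\begin{equation}\label{eq:removal}
\omega_{k,\lambda}\big(\alpha_{\lambda g}(A_R)\big)-\E\,\varpi_{n,\ell}\big(\alpha_X(A_R)\big)\;\lesssim\;\frac{\lambda}{\ell R}+\frac{\sqrt\ell}{R}+\frac1{\sqrt\lambda}+\Delta .
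\end{equation}
\end{prop}

\begin{proof}
All the states in \eqref{eq:removal} commute with $N$. After averaging $A$ over the flow of $N$, we may assume that $A$ commutes with $N$. Then $\alpha_G(A_R)$ does not change when a constant is added to $G$. We may also assume that $A$ is self-adjoint.

\medskip\noindent\emph{Step 1: a change of frame.} Put
\[
G_0=-\iint h_a^{\sgn\xi}\;\tilde k^2(\xi/\lambda,a)\,\frac{\dd\xi\,\dd a}{2\pi}\in\cE .
\]
Since $(h_a^\sigma)'=\sigma\varphi(\cdot-a)/2$, equation \eqref{eq:Y} says that the derivative of $g-G_0/\lambda$ is $-Y$. One has $\omega_K\circ\alpha_F=\omega_{\ee^{-\ii F}K\ee^{\ii F}}$. Lemmas \ref{lem:op} ii) and \ref{lem:qf} i), with $F=\lambda g-G_0$, then show that the first term of \eqref{eq:removal} equals $\omega_{\tilde k,\lambda}(\alpha_{G_0}(A_R))$ up to an error $\lesssim\lambda^{-1/2}$. We write $K=K_{\tilde k,\lambda}$.

\medskip\noindent\emph{Step 2: the auxiliary fermions.} We add four components to the fermions. They have annihilation operators $d_1,\dots,d_4$ and carry the signs $\sigma_1=\sigma_3=-$ and $\sigma_2=\sigma_4=+$. The enlarged Fock space is $\hh_{\rm aux}\otimes\hh$, where the $d_i$ act on the first factor and $c$ acts as $(-1)^{N_{\rm aux}}\otimes c$. On the fibre over the auxiliary configurations $\mathcal C_1,\dots,\mathcal C_4$, define
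\[
B=\alpha_G(A_R),\qquad G=G_0+\sum_{i=1}^4\sum_{a\in\mathcal C_i}h_a^{\sigma_i}.
\]
With $\sigma=\sigma_i$ in \eqref{eq:bold}, this definition gives the exact relation
\begin{equation}\label{eq:dB}
d_i(\theta)B=\mathbf B(\theta)\,d_i(\theta).
\end{equation}
We start from the state in which the auxiliary components are empty and the physical one is in the state $\omega_K$. The mean of $B$ is then $\omega_K(\alpha_{G_0}(A_R))$.

We modify this state in four stages. In stage $i$, we apply $\Gamma(u_r)$, where the one-particle unitary $u_r$ rotates the physical component into the $i$-th one by the angle $\vartheta(\sigma_i\xi/r)$. The parameter $r$ decreases from $L^2$ to $8\ell$ for $i=1,2$, and from $16\ell$ to $\ell$ for $i=3,4$. At its initial value, the rotation has a negligible effect for $i=1,2$ and no effect for $i=3,4$.

At any time, the state is quasi-free and is associated with the column $(f_j(\xi)K)_{0\le j\le4}$, where $j=0$ is the physical component. The functions $f_j$ are as in Lemma \ref{lem:op}, they satisfy $\sum_j f_j^2=1$, and $f_j$ is supported in $\{\sigma_j\xi>0\}$ for $j\ge1$. During stage $i$, the function $f_0$ vanishes for $\sigma_i\xi\ge(1+\eta)r$. By Lemma \ref{lem:op} iii), the mean of $G$ is
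\begin{equation}\label{eq:meanG}
\E\,G=-\iint h_a^{\sgn\xi}\,f_0^2(\xi)\,\tilde k^2(\xi/\lambda,a)\,\frac{\dd\xi\,\dd a}{2\pi}+\mathrm O\big(\sqrt{\lambda/\ell}\,\big)\qquad\text{in }\cE .
\end{equation}

\medskip\noindent\emph{Step 3: the mean of $B$ is almost constant.} Fix a stage, write $\sigma=\sigma_i$ and $d=d_i$, and let $\Psi$ be the vector representing the state at the value $r$. Then $\partial_r\Psi=(\mathsf T-\mathsf T^*)\Psi$, where
\[
\mathsf T=\int d^\dagger(\theta)\,(\kappa c)(\theta)\,\dd\theta,\qquad \kappa(\xi)=\partial_r\vartheta(\sigma\xi/r).
\]
The function $\kappa$ is supported in $\{\sigma\xi\ge r\}$. Let us check \eqref{eq:margin}, the $\theta_i$ being the physical rapidities. By \eqref{eq:meanG} and Lemma \ref{lem:op} iii), the mean of $\sigma G'(\theta)-\frac12\sum_i\varphi(\theta-\theta_i)$ equals, up to an error $\lesssim\sqrt{\lambda/\ell}$,
\[
-\iint_{\sigma\xi>0}\varphi(\theta-a)\,f_0^2(\xi)\,\tilde k^2(\xi/\lambda,a)\,\frac{\dd\xi\,\dd a}{2\pi}\;\ge\;-(1+\eta)\,r\,\sup k^2 .
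\]
Its fluctuations are typically $\mathrm O(L^{11/20})$, whereas $r\ge L^{3/5}$. By our choice of $\eta$, the left-hand side of \eqref{eq:margin} is typically larger than a fixed multiple of $r$. The bounds on the derivatives of $G$ hold whenever the auxiliary configurations are tame.

Proposition \ref{prop:exch} therefore applies to $\Phi=\kappa\,d\Psi$. Together with \eqref{eq:dB}, it gives
\[
\langle\Psi,\mathsf TB\Psi\rangle=\langle\kappa\,d\Psi,cB\Psi\rangle=\langle d\Psi,\kappa\,\mathbf B\,c\Psi\rangle+\mathrm O(L^{-\infty}),\qquad
\langle\Psi,B\mathsf T\Psi\rangle=\langle d\Psi,\mathbf B\,\kappa\,c\Psi\rangle .
\]
By \eqref{eq:avg}, the map $\theta\mapsto\mathbf B(\theta)$ is Lipschitz with constant $C/R$. The convolution kernel $\check\kappa$ of $\kappa(\xi)$ satisfies $\int|t\,\check\kappa(t)|\dd t\le Cr^{-2}$. Hence $\|[\kappa,\mathbf B]\|\le C/(Rr^2)$. Since $\|d\Psi\|^2+\|c\Psi\|^2\le\|K\|_\HS^2\le C\lambda$, we get
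\[
\big|\partial_r\langle\Psi,B\Psi\rangle\big|=2\big|\mathrm{Re}\,\langle\Psi,[B,\mathsf T]\Psi\rangle\big|\le\frac{C\lambda}{Rr^2}+\mathrm O(L^{-\infty}).
\]
After integration, the four stages change the mean of $B$ by $\lesssim\lambda/(\ell R)$.

\medskip\noindent\emph{Step 4: the decoupling.} In the final state, $f_0=\chi(\xi/\ell)$ is supported in $\{|\xi|\le2\ell\}$. The functions $f_1,f_2$ are supported in $\{|\xi|\ge8\ell\}$, and $f_3,f_4$ in $\{|\xi|\le16\ell\}$. Write $G=\E G+X+X'$, where $X$ is the centred contribution of $\mathcal C_1,\mathcal C_2$ and $X'$ is that of $\mathcal C_3,\mathcal C_4$. Lemma \ref{lem:qf} ii), applied to each coordinate in a basis of $\cE$, gives
\[
\E\|X\|_\cE^2\lesssim\lambda,\qquad \E\|X'\|_\cE^2\lesssim\ell .
\]
Replacing $\tilde k^2$ by $n$ in \eqref{eq:meanG} costs $\mathrm O(\Delta\sqrt\ell)$. The resulting integral is a constant function, because $\chi$ is even and $h_a^++h_a^-=\pi$. By \eqref{eq:avg}, we may thus replace $B$ by $\alpha_X(A_R)$, with an error $\lesssim(1+\Delta)\sqrt\ell/R$. Note that $\sqrt\ell\le R$.

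The operator $\alpha_X(A_R)$ only involves the components $0,1,2$. Let $P_0=\one_{|\xi|\le4\ell}$. By Lemma \ref{lem:op} iv), the column $(f_0K,f_1K,f_2K)$ is within $\mathrm O(\Delta)+\mathrm O(L^{-\infty})$, in Hilbert--Schmidt norm, of
\[
\big(\chi(\xi/\ell)\sqrt n\,P_0,\;\;f_1K(1-P_0),\;\;f_2K(1-P_0)\big).
\]
For this column, the one-particle density matrix has no entries between the component $0$ and the two others. The associated state is therefore a product. By Lemma \ref{lem:qf} i), its first factor is $\varpi_{n,\ell}$ and its second factor gives $X$ its original law, both up to negligible errors. This proves \eqref{eq:removal}.
\end{proof}

\subsection{The thermodynamic limit}
\label{sub:limit}

\begin{theorem}\label{thm:limit}
For each occupation function $n$, there is a linear functional $\omega_n$ on $\QQ$ such that, for all $k\in\cS$, $g\in\cE$ and $A\in\QQ$,
\begin{equation}\label{eq:limit}
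\omega_{k,L}\big(\alpha_{Lg}(A)\big)=\omega_{n^{k,g}}(A)+\mathrm O(L^{-1/25}).
\end{equation}
The remainder is uniform on bounded subsets of $\cS$, $\cE$ and $\QQ$. Moreover:
\begin{enumerate}
\item[i)] $\omega_n$ restricts to a state on $\Aloc$;
\item[ii)] $\omega_n\circ\alpha_h=\omega_n$ for every $h\in\cE$, and in particular $\omega_n$ is invariant under space-time translations;
\item[iii)] $\omega_n$ is weakly continuous on bounded subsets of $\QQ$, and in particular it is normal on each $\mathfrak A(r)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $n=n^{k,g}$, $R=L^{9/20}$, $\ell_1=L^{5/8}$ and $\ell_2=L^{3/5}$. We claim that
\begin{equation}\label{eq:claim}
\omega_{k,L}\big(\alpha_{Lg}(A)\big)-\Omega_L\lesssim L^{-1/20},\qquad\text{where}\qquad\Omega_L=\varpi_{n,\ell_2}(A_R).
\end{equation}
The automorphisms $\alpha_h$ commute with each other. By Lemmas \ref{lem:op} ii) and \ref{lem:qf} i), replacing $A$ by $A_R$ in the first term costs $\lesssim R/\sqrt L=L^{-1/20}$.

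We now apply Proposition \ref{prop:removal} with $\lambda=L$ and $\ell=\ell_1$. Here $\Delta\lesssim\ell_1^{3/2}/L=L^{-1/16}$ and $\lambda/(\ell R)=L^{-3/40}$, and the other errors are smaller. We are left with $\E\,\varpi_{n,\ell_1}(\alpha_X(A_R))$. Outside of an event of probability $\lesssim L^{-1/10}$, one has $\|X\|_\cE\le L^{11/20}$.

Fix such a value of $X$, and put $k_1=\chi(y)\sqrt{n(\theta)}$ and $g_1=X/\ell_1$. Then
\[
\varpi_{n,\ell_1}\circ\alpha_X=\omega_{k_1,\ell_1}\circ\alpha_{\ell_1g_1},\qquad\|g_1\|_\cE\le L^{-3/40}.
\]
Let $Y_1$ solve \eqref{eq:Y} for $(k_1,g_1)$. As $k_1$ is even in $y$, one has $|Y_1+g_1'|\le\varphi\star(n|Y_1|)$. Hence $\|Y_1+g_1'\|_\infty\le C\|g_1\|_\cE$, and $|Y_1|\le1/2$ on $[-\Lambda,\Lambda]$ for large $L$. It follows that $\tilde k_1(\xi/\ell_1,\theta)=\sqrt{n(\theta)}$ for $|\xi|\le2\ell_2$ and $|\theta|\le\Lambda$. For $|\theta|>\Lambda$, both sides are negligible.

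We apply Proposition \ref{prop:removal} a second time, with $\lambda=\ell_1$ and $\ell=\ell_2$. This time $\Delta$ is negligible, and so is the difference between the local occupation function and $n$. The new random variable has a mean norm $\lesssim\sqrt{\ell_1}$, which is much smaller than $R$. By \eqref{eq:avg}, it can be dropped at a cost $\lesssim\sqrt{\ell_1}/R\le L^{-1/8}$. This proves \eqref{eq:claim}.

Apart from the choice of $\chi$, the number $\Omega_L$ depends on $k$ and $g$ only through $n$. Let us use \eqref{eq:claim} with $g=0$ and the profiles $k^{(t)}=\ee^{-(y/t)^2}\sqrt{n(\theta)}$, $1\le t\le2$, keeping the same $\chi$. For these profiles $Y=0$, so the local occupation function is $n$. Since $\omega_{k^{(t)},L}=\omega_{k^{(1)},tL}$, we get
\[
\Omega_{tL}-\Omega_L\lesssim L^{-1/20}\qquad\text{for }1\le t\le2 .
\]
Summing over dyadic scales shows that $\Omega_L$ converges, with an error $\mathrm O(L^{-1/25})$. Its limit $\omega_n(A)$ equals $\lim_L\omega_{k^{(1)},L}(A)$, so it does not depend on $\chi$. This proves \eqref{eq:limit} and i).

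By \eqref{eq:avg}, replacing $A$ by $\alpha_h(A)$ changes $\Omega_L$ by $\mathrm O(1/R)$, which gives ii). On a bounded subset of $\QQ$, the functional $\omega_n$ is a uniform limit of normal states, which gives iii).
\end{proof}

\subsection{The Euler scale}
\label{sub:ghd}

Given an occupation function $n$, the dressing of a function $f$ is the solution $f^{\rm dr}$ of $f^{\rm dr}=f+\varphi\star(nf^{\rm dr})$ such that $f^{\rm dr}-f$ is bounded. The effective velocity and the density of particles are
\[
v^{\rm eff}=\frac{(\sinh)^{\rm dr}}{(\cosh)^{\rm dr}},\qquad\rho=\frac{m}{2\pi}\,n\,(\cosh)^{\rm dr}.
\]

\begin{theorem}\label{thm:ghd}
Let $k\in\cS$ and $n(\bx,\cdot)=n^{k,\,\bp\cdot\bx}$. For all $A_1,\dots,A_s\in\Aloc$ and all $\bx,\boldsymbol y_1,\dots,\boldsymbol y_s\in\R^{1,1}$,
\begin{equation}\label{eq:localeq}
\lim_{L\to\infty}\omega_{k,L}\big(A_1(L\bx+\boldsymbol y_1)\cdots A_s(L\bx+\boldsymbol y_s)\big)=\omega_{n(\bx,\cdot)}\big(A_1(\boldsymbol y_1)\cdots A_s(\boldsymbol y_s)\big),
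\end{equation}
locally uniformly in $\bx$. The function $n$ is smooth on $\R^{1,1}\times\R$ and satisfies
\begin{equation}\label{eq:ghd}
\partial_{x_0}n+v^{\rm eff}\,\partial_{x_1}n=0,\qquad \partial_{x_0}\rho+\partial_{x_1}\big(v^{\rm eff}\rho\big)=0 .
\end{equation}
Every initial datum $n|_{x_0=0}<1$ whose square root is smooth and compactly supported in $(x_1,\theta)$ is obtained from some $k\in\cS$.
\end{theorem}

\begin{proof}
The limit \eqref{eq:localeq} is \eqref{eq:limit} with $g=\bp\cdot\bx$. In this case $-g'=m(x_1\cosh\theta-x_0\sinh\theta)$. By the implicit function theorem, the solution of \eqref{eq:Y} depends smoothly on $\bx$. Differentiating \eqref{eq:Y} gives
\[
\partial_{x_1}Y=m(\cosh)^{\rm dr}>0,\qquad\partial_{x_0}Y=-m(\sinh)^{\rm dr}.
\]
Hence every function of $(Y,\theta)$ is transported with the velocity $v^{\rm eff}$. For $n=k^2(Y,\theta)$, this is the first equation in \eqref{eq:ghd}. For $\int_{-\infty}^Yk^2\dd y/2\pi$, whose $x_1$-derivative is $\rho$, it gives the second one after one differentiation.

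Given an initial datum $n$, let $\rho$ be the associated density, and set
\[
Y(x_1,\cdot)=mx_1\cosh+\,\pi\,\varphi\star\int\sgn(x_1-x)\,\rho(x,\cdot)\,\dd x .
\]
Then $\partial_{x_1}Y=m(\cosh)^{\rm dr}\ge m$, so the relation $k^2(Y(x_1,\theta),\theta)=n(x_1,\theta)$ defines a compactly supported profile. The change of variables $y=Y(x,a)$ shows that $Y$ solves \eqref{eq:Y}.
\end{proof}

\section{The thermal correlation functions}
\label{sec:thermal}

Throughout this section, $\eps\in\cE$ satisfies $\eps\ge c\cosh\theta-C$ and $|\eps'|\le C\cosh\theta$ for some $c,C>0$. We set
\begin{equation}\label{eq:w}
n=\frac1{1+\ee^{\eps}},\qquad w=\eps+\varphi\star\ln\big(1+\ee^{-\eps}\big)\in\cE .
\end{equation}
Our aim is to show that $\omega_n$ is an equilibrium state for the charge $Q_w$.

\subsection{A finite dimensional Gibbs state}

Let $U$ be a smooth even function which vanishes on $[-1,1]$, increases on $[1,\infty)$ and is affine on $[2,\infty)$. The profile
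\[
k(y,\theta)=\big(1+\ee^{\eps(\theta)+U(y)}\big)^{-1/2}
\]
is even in $y$, so $n^{k,0}=n$. Since $\sup n<1$, we can multiply $U$ by a large constant so that
\begin{equation}\label{eq:steep}
\sup_\theta\int_0^\infty k^2(y,\theta)\,\dd y<1 .
\end{equation}
Let $M=L^5$ and $U_L=M\psi_0(U/M)$. Here $\psi_0$ is smooth and non-decreasing, with $\psi_0(t)=t$ for $t\le1$ and $\psi_0(t)=2$ for $t\ge3$. The function $U_L$ is bounded by $2M$, and its derivatives are bounded uniformly in $L$. Define
\[
E=\eps(\theta)+U_L(\xi/L),\qquad P=\one_{E\le M/2},\qquad K=P\,(1+\ee^{E})^{-1/2}.
\]
The following lemma is proven in Appendix \ref{app:wall}.

\begin{lemma}\label{lem:wall}
The rank of $P$ is $\lesssim LM$. One has $\|K-K_{k,L}\|_\HS\lesssim L^{-1/2}$ and $\|EK\|_\HS\lesssim L^{1/2}$, while $\|\one_{|\theta|>\Lambda/2}K\|_\HS$ is negligible.
\end{lemma}

Thus $\omega_K$ is the Gibbs state of $\sH=\dd\Gamma(E)$ on the finite dimensional range of $\Pi=\Gamma(P)$. Let $\Psi$ be a vector representing it. By Lemma \ref{lem:qf} and Theorem \ref{thm:limit}, one has $\|\sH\Psi\|\lesssim L$, and $\omega_K\to\omega_n$ pointwise on $\QQ$.

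\subsection{The effect of the walls}

Although the walls are at a distance of order $L$ from $A$, their commutator with $A$ does not vanish in the limit.

\begin{prop}\label{prop:wall}
Let $A=(A_0)_R$, where $A_0\in\QQ$ and $R>0$ are fixed. Then
\begin{equation}\label{eq:comm}
\langle A\Psi,[\sH,A]\Psi\rangle=\omega_K\big(A^*[Q_w,A]\big)+o(1).
\end{equation}
\end{prop}

\begin{proof}
Put $\Psi'=A\Psi$. We first check the hypotheses of Proposition \ref{prop:exch}, with $G=0$. By Lemma \ref{lem:wall}, the configurations are typically tame in $\Psi$. By Lemmas \ref{lem:wall} and \ref{lem:op} iii), and by \eqref{eq:steep}, the mean of $\frac12\sum_i\varphi(\theta-\theta_i)$ is at most $(1-c_1)L$ for some $c_1>0$. So \eqref{eq:margin} holds typically in $\Psi$ for every $r\ge L-\sqrt L$.

The same is true in $\Psi'$. Indeed, let $h$ be $1$ or $\varphi(\theta-\cdot)$, and let $\bar q=\omega_K(Q_h)$. By \eqref{eq:avg} and Lemma \ref{lem:qf} iii),
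\[
\|(Q_h-\bar q)^j\Psi'\|\le C_j\big\|(1+|Q_h-\bar q|)^j\Psi\big\|\lesssim L^{j/2}.
\]
To control the large rapidities, take a Gevrey function $h\ge0$ equal to $0$ for $|\theta|\le\Lambda/2$ and to $1$ for $|\theta|\ge\Lambda/2+1$, with $\|h\|_\cE\le C\ee^{-\Lambda}$. Then
\[
\|\one_{Q_h\ge1}\,A\,\one_{Q_h=0}\|\le\|\mathrm{ad}^j_{Q_h}(A)\|\le\|A_0\|\big(C\sqrt j\,\ee^{-\Lambda}/R\big)^j,
\]
which is negligible for $j=\lceil\ln L\rceil$. Since $Q_h=0$ typically in $\Psi$, the configurations are typically tame in $\Psi'$.

Now $\sH=Q_\eps+\sum_\sigma\dd\Gamma(\kappa_\sigma)$, where $\kappa_\sigma(\xi)=U_L(\xi/L)\one_{\sigma\xi>0}$ is smooth and supported in $\{\sigma\xi\ge L\}$. Fix $\sigma$ and write $\kappa=\kappa_\sigma$. We apply Proposition \ref{prop:exch} once to $A$ and once to $A^*$:
\[
\langle\Psi',[\dd\Gamma(\kappa),A]\Psi\rangle=\langle\kappa\,c\Psi',cA\Psi\rangle-\langle cA^*\Psi',\kappa\,c\Psi\rangle
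=\langle c\Psi',[\kappa,\zeta\mathbf A]\,c\Psi\rangle+\mathrm O(L^{-\infty}).
\]
By \eqref{eq:avg}, the function $\zeta\mathbf A$ is smooth in norm. Expand it as a Fourier integral, and use
\[
[\kappa(\xi),\ee^{\ii\nu\theta}]=\ee^{\ii\nu\theta}\big(\kappa(\xi-\nu)-\kappa(\xi)\big),\qquad|\kappa''|\le CL^{-2}.
\]
This gives $[\kappa,\zeta\mathbf A]=\ii(\zeta\mathbf A)'\kappa'(\xi)$, up to an operator of norm $\lesssim L^{-2}$. As $\|c\Psi'\|\,\|c\Psi\|\lesssim L$, this remainder contributes $o(1)$. The term containing $\zeta'$ is negligible. Further,
\[
\mathbf A'(\theta)=\alpha_{h^\sigma_\theta}(D_\theta),\qquad D_\theta=-\frac{\ii\sigma}2\,[Q_{\varphi(\cdot-\theta)},A].
\]
Write $\zeta(\theta)D_\theta=\int\ee^{\ii\nu\theta}D^\nu\dd\nu$. By Lemma \ref{lem:avg}, for every $j$ the operators $\Lambda^{-1}(1+|\nu|)^jD^\nu$ form a bounded subset of $\QQ$. In particular, the values $|\nu|>\sqrt L$ give a negligible contribution. For the other values, the vector $\ee^{\ii\nu\theta}\kappa'(\xi)c\Psi$ has its spectrum in $\{\sigma\xi\ge L-\sqrt L\}$. We can thus apply Proposition \ref{prop:exch} again, to $(D^\nu)^*$, and obtain
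\begin{equation}\label{eq:step}
\langle\Psi',[\dd\Gamma(\kappa),A]\Psi\rangle=\ii\int\big\langle\Psi',D^\nu\,\dd\Gamma\big(\ee^{\ii\nu\theta}\kappa'(\xi)\big)\Psi\big\rangle\,\dd\nu+o(1).
\end{equation}

Since $|\kappa'|\le C/L$, Lemma \ref{lem:qf} ii) allows us to replace $\dd\Gamma(\ee^{\ii\nu\theta}\kappa')$ by its mean, with an error $\lesssim L^{-1/2}$. We compute this mean by Lemma \ref{lem:wall} and the argument of Lemma \ref{lem:op} iii). Up to an error $\lesssim(1+|\nu|)/L$, it equals
\[
\iint_{\sigma y>0}\frac{\ee^{\ii\nu\theta}\,U'(y)}{1+\ee^{\eps(\theta)+U(y)}}\,\frac{\dd y\,\dd\theta}{2\pi}
=\sigma\int\ee^{\ii\nu\theta}\ln\big(1+\ee^{-\eps(\theta)}\big)\frac{\dd\theta}{2\pi}.
\]
The right-hand side of \eqref{eq:step} is therefore
\[
\ii\sigma\int\ln\big(1+\ee^{-\eps(\theta)}\big)\langle\Psi',D_\theta\Psi\rangle\frac{\dd\theta}{2\pi}+o(1)
=\frac12\big\langle\Psi',[Q_{\varphi\star\ln(1+\ee^{-\eps})},A]\Psi\big\rangle+o(1).
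\]
Adding the two walls and the commutator with $Q_\eps$ gives \eqref{eq:comm}.
\end{proof}

\subsection{The KMS condition}

We use the Roepstorff--Araki--Sewell theorem \cite[Theorem 5.3.15]{BR}. A state $\omega$ of a $C^*$-dynamical system with generator $\ii[H,\cdot\,]$ is KMS at inverse temperature $\beta$ if and only if
\begin{equation}\label{eq:ras}
\beta\,\omega\big(A^*[H,A]\big)\ge s\big(\omega(A^*A),\omega(AA^*)\big),\qquad s(u,v)=u\ln(u/v),
\end{equation}
for all $A$ in the domain of the generator. The function $s$ is extended to $u,v\ge0$ by lower semi-continuity. The next statement shows that $\omega_n$ is the generalised Gibbs ensemble associated with $Q_w$.

\begin{prop}\label{prop:eeb}
Let $n$ and $w$ be given by \eqref{eq:w}, and let $A=(A_0)_R$ with $A_0\in\QQ$ and $R>0$. Then
\[
\omega_n\big(A^*[Q_w,A]\big)\ge s\big(\omega_n(A^*A),\omega_n(AA^*)\big).
\]
\end{prop}

\begin{proof}
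The three products belong to $\QQ$ by Lemmas \ref{lem:ql} iii) and \ref{lem:avg}. We apply \eqref{eq:ras} to the Gibbs state $\omega_K$ and to the operator $\Pi A\Pi$:
\begin{equation}\label{eq:finite}
\langle A\Psi,\Pi\,[\sH,A]\Psi\rangle\ge s\big(\|\Pi A\Psi\|^2,\|\Pi A^*\Psi\|^2\big).
\end{equation}
It remains to remove $\Pi$. By Proposition \ref{prop:wall} and the bound $\|\sH\Psi\|\lesssim L$, one has $\langle A\Psi,\sH A\Psi\rangle\lesssim L$. Also, $1-\Pi\le\dd\Gamma(1-P)\le4M^{-1}(\sH+CN)$. Hence
\[
\|(1-\Pi)A\Psi\|\lesssim(L/M)^{1/2}=L^{-2},
\]
and the same holds for $A^*$. As $\sH\ge-CN$, the left-hand side of \eqref{eq:finite} is at most
\[
\langle A\Psi,[\sH,A]\Psi\rangle+C\|(1-\Pi)A\Psi\|\big(\|NA\Psi\|+\|\sH\Psi\|\big)=\omega_K\big(A^*[Q_w,A]\big)+o(1).
\]
We conclude by letting $L\to\infty$.
\end{proof}

\begin{theorem}\label{thm:kms}
Let $\beta>0$. The TBA equation
\begin{equation}\label{eq:tba}
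\eps(\theta)=\beta m\cosh\theta-\int\varphi(\theta-a)\ln\big(1+\ee^{-\eps(a)}\big)\frac{\dd a}{2\pi}
\end{equation}
has a unique solution with $\eps-\beta m\cosh$ bounded. For $n=1/(1+\ee^\eps)$, the state $\omega_n$ satisfies the KMS condition at inverse temperature $\beta$. That is, for all $A,B\in\Aloc$, there is a function $F$ which is bounded and continuous on the strip $0\le\mathrm{Im}\,t\le\beta$, holomorphic inside, and such that
\[
F(t)=\omega_n\big(A\,B(t,0)\big),\qquad F(t+\ii\beta)=\omega_n\big(B(t,0)\,A\big)\qquad\text{for }t\in\R .
\]
\end{theorem}

\begin{proof}
The solvability of \eqref{eq:tba} is known \cite{FKS}; here is the short argument. Put $u=\beta m\cosh-\eps$. For $C$ large, the map $u\mapsto\varphi\star\ln(1+\ee^{u-\beta m\cosh})$ preserves the set $\{0\le u\le C\}$. It is a contraction there, with constant $1/(1+\ee^{\beta m-C})$. Its fixed point is bounded and holomorphic in a strip. So $\eps$ satisfies the assumptions of this section, and $Q_w=\beta H$.

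Let $\mathfrak D$ be the $*$-algebra of the local operators $A$ for which $t\mapsto A(t,0)$ is smooth in norm. Its closure is a $C^*$-dynamical system. As $\mathfrak D$ is invariant under the dynamics, it is a core for the generator. Let $A\in\mathfrak D$. When $R\to0$, the operators $A_R$, $A_R^*$ and $[H,A_R]=[H,A]_R$ converge strongly to $A$, $A^*$ and $[H,A]$. By Lemmas \ref{lem:avg} and \ref{lem:ql} iii), their pairwise products stay in a bounded subset of $\QQ$. Theorem \ref{thm:limit} iii) then allows us to let $R\to0$ in Proposition \ref{prop:eeb}. This gives \eqref{eq:ras} on $\mathfrak D$, hence on the whole domain of the generator. So the KMS condition holds for $A,B\in\mathfrak D$.

General local operators $A,B$ are strong limits of their time averages over shrinking intervals. These averages belong to $\mathfrak D$, are bounded in norm and lie in a fixed $\mathfrak A(r)$. By local normality, the boundary values of the associated functions $F$ converge boundedly and pointwise to continuous functions. The Poisson representation on the strip gives the claim.
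\end{proof}

\section{Conclusion}

We constructed the thermal states and the generalised Gibbs ensembles of the Sinh-Gordon model from its $S$-matrix, and proved that they describe slowly modulated states on the Euler scale. The TBA equation came out of the KMS condition, and the dressing came out of the self-consistent position \eqref{eq:Y} of a local operator in the cloud. No Bethe equation was needed for either.

Several questions are not settled here. The correlation functions are obtained as limits of explicit traces, and we have not proven that they are given by the LeClair--Mussardo series \cite{LM,PS}. The theorems concern bounded operators, and extending them to point-like fields requires energy bounds that are local in space. The hydrodynamic statement is proven for the initial states $\omega_{k,L}$ only. Finally, we have not shown that the KMS state at a given temperature is unique.

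\appendix

\section{Auxiliary results}
\label{app}

\subsection{Quasi-free states}

\begin{proof}[Proof of Lemma \ref{lem:qf} ---]
i) This is a form of the Powers--St\o rmer estimate \cite{PSt}. The Hilbert--Schmidt operator
\[
\Psi_K=\det(1-K^*K)^{1/2}\,\Gamma\big(K(1-K^*K)^{-1/2}\big)
\]
is a unit vector representing $\omega_K$. Let $V$ be the isometry with components $K$ and $(1-K^*K)^{1/2}$, and let $V'$ be the one associated with $K'$. Then $|\langle\Psi_K,\Psi_{K'}\rangle|=|\det V^*V'|$, so that
\[
1-|\langle\Psi_K,\Psi_{K'}\rangle|^2\le\Tr\big(1-V'^*VV^*V'\big)=\|(1-VV^*)V'\|_\HS^2\le\|V-V'\|_\HS^2 .
\]
The power series of the square root gives $\|V-V'\|_\HS\le C(c_0)\|K-K'\|_\HS$.

ii) By Wick's theorem, the square of the left-hand side is $\Tr\big(K^*b^*(1-KK^*)bK\big)$.

iii) One has $\omega_K(\ee^{tQ_h})=\det\big(1+K^*(\ee^{th}-1)K\big)\le\exp\Tr K^*(\ee^{th}-1)K$. For $|t|\le1$, this gives $\omega_K\big(\ee^{t(Q_h-\omega_K(Q_h))}\big)\le\exp(Ct^2\|K\|_\HS^2)$. Take $t=\pm(1+\|K\|_\HS)^{-1}$.
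\end{proof}

\subsection{The quantisation}

\begin{proof}[Proof of Lemma \ref{lem:op} ---]
Statement i) is the standard bound on the norm of a semiclassical operator whose symbol has bounded derivatives \cite{Zw}, the small parameter being $1/\lambda$. For the others, we use Plancherel's identity in the form
\begin{equation}\label{eq:planch}
\big\|(\theta-\theta')^j\,u(\theta')\Op(a)(\theta,\theta')\big\|_{L^2}=(2\pi)^{-1/2}\|u\,\partial_\xi^ja\|_{L^2}.
\end{equation}

ii) Multiplying the kernel of $K$ by $\ee^{-\ii\lambda g'(\theta')(\theta-\theta')}$ gives exactly the kernel of $K_{k_g,\lambda}$. This factor differs from $\ee^{-\ii\lambda(g(\theta)-g(\theta'))}$ by at most $C\lambda(\theta-\theta')^2\cosh^2\theta'$. This follows from Taylor's formula for $|\theta-\theta'|\le1$, and is trivial otherwise. By \eqref{eq:planch} with $j=2$, the error is $\mathrm O(\lambda\cdot\lambda^{-3/2})$. In the same way, $\ee^{-\ii R(\sZ(\theta)-\sZ(\theta'))}-1$ is bounded in mean square by $C(1+R)|\theta-\theta'|\cosh^2\theta'$, where $1+R$ can be replaced by $R$ because $\E\sZ(\theta)^2\le C\cosh^4\theta$ and $K$ has rapidly decaying weights in $\theta'$ when $R\ge1$. We only use the bound for $R=L^{9/20}$, and it then follows from \eqref{eq:planch} with $j=1$.

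iii) The trace is the integral of $\psi(\theta)$ against the squared modulus of the kernel of $f(\xi)K$. Replacing $\psi(\theta)$ by $\psi(\theta')$ gives the main term. By \eqref{eq:planch} and the Cauchy--Schwarz inequality, the error is $\mathrm O(\ell^{-1/2}\lambda^{1/2})$.

iv) The symbol is negligible for $|\theta'|>\Lambda/4$, and the kernel is negligible for $|\theta-\theta'|>1$ by \eqref{eq:planch}. For the second claim, the kernel of $\Op(a)$ in the $\xi$-representation is the Fourier transform of $a(\xi,\cdot)$ at the point $\xi-\xi'$. Its part with $|\xi-\xi'|\ge\ell$ has a norm at most $C\ell^{-j}\|\partial_\theta^ja\|_{L^2}$.

v) Let $\psi$ be a cut-off equal to $1$ on $[-t,t]$ and supported in $[-t-1,t+1]$. Between the two indicator functions, $\kappa(\xi)$ may be replaced by $\pm\,\mathrm{ad}_\psi^j(\kappa(\xi))$. Expanding $\psi$ as a Fourier integral expresses this commutator through finite differences of $\kappa$ of order $j$. Its norm is at most $\|\kappa^{(j)}\|_\infty\big(C\int|\nu\hat\psi(\nu)|\dd\nu\big)^j\lesssim L^{-j/2}$.
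\end{proof}

\subsection{The one-particle operator with walls}
\label{app:wall}

\begin{proof}[Proof of Lemma \ref{lem:wall} ---]
Here $U$ and $U_L$ stand for the operators $U(\xi/L)$ and $U_L(\xi/L)$.

\emph{The rank.} If $\psi=P\psi$ is a unit vector, then the means of $U_L$ and of $\eps-\inf\eps$ in $\psi$ are both at most $M/2+C$. Hence $\|\one_{U<M}\one_{\eps<100M}\psi\|\ge1/2$ for large $L$. It follows that $\operatorname{rank}P\le4\|\one_{U<M}\one_{\eps<100M}\|_\HS^2\lesssim LM$.

\emph{The comparison with $K_{k,L}$.} Let $F(t)=(1+\ee^t)^{-1/2}$. Since $\ee^{t/4}F(t)$ is a Schwartz function, we can write $F(t)=\int\ee^{-zt}\hat F(\tau)\dd\tau$ with $z=1/4+\ii\tau$ and $\hat F$ in the Schwartz class. Duhamel's formula gives
\[
\ee^{-z\eps}\ee^{-zU_L}-\ee^{-zE}=z\int_0^1\ee^{-(1-s)zE}\,[U_L,\ee^{-sz\eps}]\,\ee^{-szU_L}\,\dd s .
\]
The assumptions on $\eps$ give $\|(\ee^{-sz\eps})'\|_{L^2}\le C|z|$. We estimate the integrand in the $\xi$-representation, splitting its last factor into two parts. On $\{U\le M\}$, we use the Lipschitz bound on $U_L$ and $\|\ee^{-sU/4}\|_{L^2(\dd\xi)}\le C(L/s)^{1/2}$. On $\{U>M\}$, we use $|\ee^{-szU_L}|\le\ee^{-sM/4}$ and $\|[U_L,u]\|_\HS\le C(M/L)^{1/2}\|u'\|_{L^2}$. Both parts have a Hilbert--Schmidt norm at most $C|z|(sL)^{-1/2}$. Hence
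\[
\Big\|F(E)-\int\ee^{-z\eps}\ee^{-zU_L}\hat F(\tau)\,\dd\tau\Big\|_\HS\le CL^{-1/2}.
\]
Replacing $U_L$ by $U$ in this integral produces $K_{k,L}^*$, and changes it by $\mathrm O(\ee^{-M/4})$ in operator norm. As $P$ has a polynomial rank, we get $\|K-PK_{k,L}^*\|_\HS\lesssim L^{-1/2}$. Next, $1-P\le4M^{-1}(E-\inf\eps)$, while $\eps K_{k,L}^*$ and $(\xi/L)K_{k,L}^*$ have Hilbert--Schmidt norms $\mathrm O(L^{1/2})$. So $\|(1-P)K_{k,L}^*\|_\HS^2\lesssim L/M$. Since $K=K^*$, this proves that $\|K-K_{k,L}\|_\HS\lesssim L^{-1/2}$.

\emph{The tails.} The eigenvalues of $E$ above $(\ln L)^2$ contribute negligibly to $K$ and to $EK$. This gives $\|EK\|_\HS\lesssim L^{1/2}$. Now let $\psi$ be a unit eigenvector with eigenvalue $e\le(\ln L)^2$. Fix $J$, and take cut-offs $\chi_0,\dots,\chi_J$ which vanish for $|\theta|\le\Lambda/4$ and equal $1$ for $|\theta|\ge\Lambda/2$. We require that $\chi_{j-1}=1$ within distance $1$ of $\operatorname{supp}\chi_j$. On these supports, $\eps-e\ge1$. Therefore
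\[
\|\chi_j\psi\|^2\le\langle\chi_j\psi,(E-e)\chi_j\psi\rangle=\langle\chi_j\psi,[U_L,\chi_j]\psi\rangle .
\]
The commutator has a norm $\lesssim1/L$, and $[U_L,\chi_j](1-\chi_{j-1})$ is negligible by Lemma \ref{lem:op} v). Thus $\|\chi_j\psi\|\lesssim L^{-1}\|\chi_{j-1}\psi\|+\mathrm O(L^{-\infty})$, and $\|\chi_J\psi\|\lesssim L^{-J}$. As $J$ is arbitrary and the number of eigenvectors is polynomial in $L$, the last claim follows.
\end{proof}

\end{document}
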